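\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\SO}{{\mathcal O}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ML}{\operatorname{ML}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\ol}{\overline}
\newcommand{\dg}{\rightsquigarrow}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\begin{document}
\title{Logarithmic degenerations of affine spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a family of smooth complex affine varieties over a curve which has a smooth projective completion
with relatively simple normal crossing boundary. We ask whether a special fiber is the affine space $\A^n$
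when all the other fibers are. This holds for $n\le 2$, and the analogue for $\BP^n$ holds for every $n$.
We prove that it fails for every $n\ge 10$. More precisely, two successive degenerations of this kind lead
from $\A^n$ to an explicit hypersurface which is not $\A^1$-connected and has non-trivial Makar-Limanov
invariant. The proof uses completions prescribed along a divisor and the degeneration of a line in $\A^3$
to a cuspidal plane curve.
\end{abstract}

\maketitle

\section*{Introduction}

A smooth limit of projective spaces is a projective space. By a theorem of Siu \cite{Siu}, this is true even
among compact complex manifolds. To ask the same question for the affine space, one has to control the family
at infinity. Indeed, if $F=0$ is any smooth hypersurface in $\A^n$, the family $ty=F$ with parameter $t$ has
general fiber $\A^n$ and special fiber $\{F=0\}\times\A^1$. The natural setting is that of logarithmic
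deformations in the sense of Kawamata \cite{Kawamata}, in which a completion and its boundary divisor move
together with the variety. Our question is whether a limit of affine spaces in such a family is an affine space.

All fibers of such a family are diffeomorphic. Hence the answer is positive for $n=1$, and for $n=2$ by
Ramanujam's theorem \cite{R}. For $n\ge3$, a counterexample has to be an exotic affine space, i.e., a variety
diffeomorphic to $\R^{2n}$ but not isomorphic to $\A^n$. Deformations of exotic affine spaces into one another
were constructed by Flenner and Zaidenberg \cite{FZ,Z}. We know of no earlier result which decides, for some
$n\ge3$, whether $\A^n$ itself can degenerate to one of them.

We show that it can for every $n\ge10$ (Theorem \ref{thm:main}). Put
\[
F=\frac{(1+s_0s_1)^{13}-(1+s_0s_2)^{12}}{s_0}-1\ \in\ \C[s_0,s_1,s_2].
\]
The equation $F=0$ defines one of the contractible surfaces of tom Dieck and Petrie \cite{tDP}. We construct
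two logarithmic degenerations
\[
\A^n\ \dg\ \{uv=F\}\times\A^{n-4}\ \dg\ \{u^{12}v^{13}=F\}\times\A^{n-4},
\]
where an arrow points from the general fiber to the special fiber (Theorem \ref{thm:chain}). Two general
points of the last variety are not joined by a polynomial curve. So, if the variety in the middle is not
$\A^n$, the first family is a counterexample, and otherwise the second one is. We do not need to decide which
case occurs. Recall that in smooth projective families even rational connectedness is preserved \cite{KMM}.

In section one, we show that a completion of a smooth principal divisor, with boundary supporting an ample
divisor, is induced by a normal completion of the ambient affine variety. In section two, this allows us to
rotate the center of an affine modification without changing its behavior at infinity, which gives the second
degeneration. Moving the center is also the source of the families in \cite{Z}. The rotation turns a fiber
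having a reduced component into a fiber all of whose components are multiple, with coprime multiplicities.
The role of such fibers as an obstruction to curves was brought out by Campana \cite{Campana}; see
\cite[\S4]{Zhu} for an example among open surfaces.

Section three contains the stable isomorphisms which connect the two families. They are obtained by the fiber
product argument of Danielewski \cite{Dan} and by Asanuma's comparison of two embeddings of one variety
\cite{Asanuma}. In section four, we construct the first degeneration. It comes from a line in $\A^3$ which is
flattened onto a cuspidal plane curve. In section five, we prove the main theorems.

The hypersurfaces $uv=F$ were studied by Kaliman and Zaidenberg \cite{KZ}. Exotic affine spaces of another
kind, namely counterexamples to cancellation, have been found recently \cite{OpenAI,ADWW}. We make no use of
them.

\section{Normal completions prescribed along a divisor}

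The ground field is $\C$ throughout, and $T=\Spec\C[t]$. We abbreviate simple normal crossing as SNC.
A {\em normal completion} of a smooth variety $X$ is a smooth projective variety containing $X$ as the
complement of an SNC divisor. A morphism $f:Y\to T$ is a {\em log smooth family} if it extends to a smooth
projective morphism $\ol Y\to T$ such that $D=\ol Y\setminus Y$ is an SNC divisor and every intersection of
irreducible components of $D$ is smooth over $T$. We then say that $D$ is {\em relatively SNC} and that
$(\ol Y,D)$ is a {\em relative normal completion} of $Y$. By Ehresmann's theorem for pairs, the fibers
$Y_t=f^{-1}(t)$ are diffeomorphic to each other.

For smooth affine varieties $X$ and $X'$, we write
\[
X\dg X'
\]
if there is a log smooth family $Y\to T$ with $Y$ affine, $Y_t\cong X$ for every closed point $t\ne0$, and
$Y_0\cong X'$. This implies $X\times\A^j\dg X'\times\A^j$ for every $j\ge 0$.

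We use resolution of singularities in the following form \cite{Szabo,BM}.

\begin{lem}\label{lem:res}
Let $X$ be a quasi-projective variety, $D\subsetneq X$ a closed subset and $X^\circ$ an open set containing
$X\setminus D$. Suppose that $X^\circ$ is smooth and that $D\cap X^\circ$ is an SNC divisor. Then, after
finitely many blowing-ups with centers lying over $X\setminus X^\circ$, the variety becomes smooth and the
inverse image of $D$ becomes an SNC divisor.
\end{lem}

The main result of this section is the following.

\begin{thm}\label{thm:completion}
Let $V$ be a smooth affine variety and let $p$ be a nonzero regular function on $V$ whose zero scheme $\Delta$
is smooth, not necessarily connected. Let $\ol\Delta$ be a normal completion of $\Delta$ whose boundary is the
support of an ample effective divisor. Then $V$ has a normal completion $\ol V$ such that the closure of
$\Delta$ in $\ol V$ is $\ol\Delta$ and $(\ol V\setminus V)+\ol\Delta$ is an SNC divisor.
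\end{thm}

\begin{proof}
Choose a very ample effective divisor $H$ with support $\ol\Delta\setminus\Delta$. It gives an embedding
$\ol\Delta\subset\BP^r$, with homogeneous coordinates $\xi_0,\dots,\xi_r$, such that $H$ is cut out by
$\xi_0$. Lift the functions $\xi_i/\xi_0$ on $\Delta$ to functions $x_i$ on $V$. The ring $\SO(V)$ is
generated by the $x_i$ and finitely many multiples of $p$. We add these multiples to the list of the $x_i$,
which amounts to embedding $\BP^r$ linearly in a larger projective space. Thus we may assume that $V$ is closed
in $\A^r=\{\xi_0\neq0\}$, that the closure of $\Delta$ in $\BP^r$ is $\ol\Delta$, and that
$H=\ol\Delta\cap\{\xi_0=0\}$.

Let $\Phi_1,\dots,\Phi_e$ be homogeneous polynomials, of positive degrees $d_1,\dots,d_e$, which define
$\ol\Delta$ as a subscheme of $\BP^r$. There are polynomials $G_j$ such that
\[
\Phi_j(1,x)=p\,G_j(x)\quad\text{on }V.
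\]
Take an integer $N\ge0$ with $N\ge\deg G_j$ for all $j$. Let $L$ be the total space of $\SO_{\BP^r}(-N)$. Over
the chart $\xi_i\neq0$ it has a fiber coordinate $p_i$, with $p_i=p_0x_i^N$. Embed $V$ in $L$ as the graph
$p_0=p$, and let $V'$ be its closure in the $\BP^1$-bundle completing $L$. Then $V'$ is a projective variety
and $V=V'\cap\{\xi_0\ne0\}$. We regard $\ol\Delta$ as lying in the zero section of $L$. It is the closure of
$\Delta$ in $V'$.

Fix $i\ge1$ and put $\sigma=\xi_0/\xi_i$. On the part of $V'\cap L$ over the chart $\xi_i\ne0$, we have
\begin{equation}\label{eq:chart}
\frac{\Phi_j(\xi)}{\xi_i^{d_j}}=\sigma\,p_i\,\frac{G_j(x)}{x_i^{N+d_j-1}}\qquad(1\le j\le e),
\end{equation}
and the last factor is regular on the chart by the choice of $N$. Hence the Cartier divisor $\{p_i=0\}$ of $V'$
is a closed subscheme of $\ol\Delta$. Since it contains $\ol\Delta$, it is equal to $\ol\Delta$ over this
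chart. In particular, $V'$ is smooth along $\ol\Delta$.

Let $Q$ be a point of $\ol\Delta\setminus\Delta$ in the chart and let $D'$ be the Cartier divisor
$\{\sigma=0\}$ of $V'$. By (\ref{eq:chart}), $D'$ is near $Q$ a closed subscheme of $H\times\A^1$, where $p_i$
is the coordinate of $\A^1$. The surjection
\[
\SO_{H\times\A^1,Q}\longrightarrow\SO_{D',Q}
\]
is an isomorphism modulo $p_i$, since both sides then become $\SO_{H,Q}$. Moreover, $p_i$ is not a zero divisor
in $\SO_{D',Q}$, because $p_i,\sigma$ is a regular sequence in the local ring $\SO_{V',Q}$. So the kernel $I$
satisfies $I=p_iI$, and $I=0$ by Nakayama's lemma.

It follows that the reduced components of $D'$ at $Q$ are the $H_l\times\A^1$, where the $H_l$ are the reduced
components of $H$ through $Q$, and that they meet $\ol\Delta$ scheme-theoretically in the $H_l$. Since
$\sum H_l$ is an SNC divisor on $\ol\Delta$, the local equations of these components and $p_i$ form a part of a
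regular system of parameters of $\SO_{V',Q}$. Thus $(V'\setminus V)\cup\ol\Delta$ is an SNC divisor on a smooth
open neighborhood of $V\cup\ol\Delta$. We obtain $\ol V$ by Lemma \ref{lem:res}.
\end{proof}

The next lemma will be used to pass from a family of non-affine varieties to a family of affine ones.

\begin{lem}\label{lem:torsor}
Let $U\to T$ be a log smooth family with a relative normal completion $(\ol U,D)$, and let $K$ be a vector
bundle on $\ol U$. Then every torsor $Y\to U$ under $K|_U$ is a log smooth family over $T$.
\end{lem}

\begin{proof}
The inclusion $U\subset\ol U$ is an affine morphism, so $H^1(U,K)=\varinjlim H^1(\ol U,K(nD))$. Hence $Y$ is
the restriction of a torsor on $\ol U$ under $K(nD)$ for some $n$. This torsor is the complement of a
hyperplane subbundle in a projective bundle $\ol Y\to\ol U$. The subbundle and the inverse image of $D$ form a
relatively SNC divisor, whose complement is $Y$.
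\end{proof}

\section{Degenerations of affine modifications}

Let $\Delta$ be a smooth divisor on a smooth variety $V$ and let $Z\subset\Delta$ be a smooth closed
subvariety. The {\em affine modification} of $V$ along $\Delta$ with center $Z$ is obtained by blowing up $Z$
and removing the proper transform of $\Delta$ (see \cite{KZ}). If $\Delta$ is defined by $p=0$ and $Z$ is the
divisor on $\Delta$ defined by $q=0$, it is the hypersurface $pw=q$ in $V\times\A^1$.

\begin{thm}\label{thm:rotation}
Let $W$ be a smooth affine variety and let $p,u\in\SO(W)$ with $p\neq 0$. Suppose that the zero scheme of $p$
is isomorphic to $C\times\A^1$ with $C$ smooth, in such a way that $u$ restricts to the coordinate of $\A^1$.
Put $W'=\{pw=u\}\subset W\times\A^1$. Then
\[
W\times\A^1\dg W'\times\A^1.
\]
\end{thm}

\begin{proof}
Consider the affine variety
\[
Y=\{pw=u-tz\}\subset W\times\Spec\C[z,w]\times T.
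\]
For $t\ne0$ the equation can be solved for $z$, whence $Y_t\cong W\times\A^1$. Clearly $Y_0=W'\times\A^1$.
It remains to find a relative normal completion of $Y$.

Put $V=W\times\Spec\C[z]$. The zero scheme of $p$ in $V$ is $\Delta=C\times\A^2$, where $\A^2$ has the
coordinates $(u,z)$. Take a normal completion $\ol C$ of $C$ by applying Lemma \ref{lem:res} to the projective
closure of an affine embedding. The boundary of $\ol C$ is then the support of an ample effective divisor,
namely a large multiple of the hyperplane at infinity minus a suitable exceptional divisor. So the same holds
for $\ol\Delta=\ol C\times\BP^2$. Let $\ol V$ be as in Theorem \ref{thm:completion} and put
$D=\ol V\setminus V$.

Let $\Lambda\subset\BP^2\times T$ be the family of lines $u=tz$. Each of these lines, including the one for
$t=0$, is transversal to the line at infinity. Put $\ol Z=\ol C\times\Lambda\subset\ol\Delta\times T$.
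At every point of $\ol Z$ we can therefore choose local coordinates
\[
t,\ \pi,\ q,\ \sigma_1,\dots,\sigma_j,\ \dots
\]
on $\ol V\times T$ such that $\ol\Delta\times T=\{\pi=0\}$, $\ol Z=\{\pi=q=0\}$ and
$D\times T=\{\sigma_1\cdots\sigma_j=0\}$. Let $\ol Y$ be the blowing-up of $\ol V\times T$ along $\ol Z$.
The coordinates show that $\ol Y$ is smooth over $T$, and that the proper transform of $\ol\Delta\times T$ and
the inverse image of $D\times T$ form a relatively SNC divisor. Its complement is the affine modification of
$V\times T$ along $\{p=0\}$ with center $\{p=u-tz=0\}$, which is $Y$.
\end{proof}

The following threefolds show the effect of this degeneration in the simplest case.

\begin{example}\label{ex:threefold}
Let $W$ be the surface $u^2v=s^2-1$ and let $p=v$. The family of Theorem \ref{thm:rotation} is
\[
Y_t=\{v(vw+tz)^2=s^2-1\}\subset\A^4.
\]
For $t\ne0$, the fiber $W\times\A^1$ is isomorphic to the product of the smooth affine quadric surface with
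$\A^1$, by Danielewski's theorem \cite{Dan}. The special fiber is defined by $v^3w^2=s^2-1$. The function $s$
is constant along every morphism $\A^1\to Y_0$. For otherwise $s$ would become a polynomial of degree $d>0$
such that all roots of $s-1$ and $s+1$ are multiple, and its derivative would have at least $d$ roots counted
with multiplicity.
\end{example}

\section{Stable isomorphisms of the hypersurfaces $u^kv=F$}

Let $g,m\in\C[x,y]$ and let $c=(c_1,c_2)$ be a point of $\A^2$ other than the origin. In this section we assume
the following condition.
\begin{enumerate}
\item[$(*)$]
The polynomial $g$ vanishes at the origin, and on $\A^2\setminus\{0\}$ the polynomials $g$ and $m$ generate the
ideal sheaf of the reduced point $c$.
\end{enumerate}
In particular, $c$ is a smooth point of the curve $g=0$. Put
\[
F_g=\frac{g(c_1+s_0s_1,\ c_2+s_0s_2)}{s_0}-1\ \in\ \C[s_0,s_1,s_2].
\]
Let $B=\A^3\setminus\{0\}$, with coordinates $(x,y,h)$, and define
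\begin{align*}
W_{k,l}(g)&=\{u^kv^l=F_g\}\subset\A^5,\\
U(g,m)&=\{g\xi+h\eta=m\}\subset B\times\Spec\C[\xi,\eta].
\end{align*}
We compare these fourfolds by means of two embeddings of one surface.

\begin{lem}\label{lem:surface}
The surface $S=\{F_g=0\}\subset\A^3$ is smooth and irreducible. It is isomorphic to the open subscheme
$\{g\xi=m,\ (x,y)\ne(0,0)\}$ of the hypersurface $g\xi=m$ in $\Spec\C[x,y,\xi]$.
\end{lem}

\begin{proof}
Where $s_0\ne0$, we use the coordinates $s_0$, $x=c_1+s_0s_1$ and $y=c_2+s_0s_2$. There $S$ is the graph
$s_0=g(x,y)$, which is smooth. The restriction of $F_g$ to $s_0=0$ is $g_x(c)s_1+g_y(c)s_2-1$, which has
nonzero differential. So $S$ is smooth, and $\SO(S)$ embeds in its localization $\C[x,y,1/g]$ at $s_0$, with
image
\[
\C\Big[x,\ y,\ \frac{x-c_1}{g},\ \frac{y-c_2}{g}\Big].
\]
The morphism $S\to\A^2$ misses the origin, because $g$ vanishes there while $x-c_1$ and $y-c_2$ do not both
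vanish. Over $\A^2\setminus\{0\}$, the condition $(*)$ shows that this algebra is generated by $\xi=m/g$ with
the single relation $g\xi=m$.
\end{proof}

The next lemma is a version, for a locally closed embedding, of an argument of Asanuma \cite{Asanuma}.

\begin{lem}\label{lem:asanuma}
There is a $G_a^3$-torsor over $U(g,m)$ whose total space is isomorphic to $W_{1,1}(g)\times\A^3$.
\end{lem}

\begin{proof}
Put $A_1=\Spec\C[x,y,\xi]$ and $A_2=\Spec\C[s_0,s_1,s_2]$. By Lemma \ref{lem:surface}, $S$ is a locally closed
subscheme of each of them. Put $X_1=U(g,m)$ and $X_2=W_{1,1}(g)$, and write $h$ for the coordinate $u$ on
$X_2$. The equations are $h\eta=m-g\xi$ and $hv=F_g$. In both cases the zero scheme of $h$ is $S\times\A^1$.
Let $\rho_i$ be its projection to $S$.

Call a $\C[h]$-scheme $R$ {\em admissible} if $h$ is not a zero divisor in $\SO_R$, and denote by $R_0$ the
zero scheme of $h$. The schemes $X_i$ are admissible. For admissible $R$, a $\C[h]$-morphism $R\to X_i$ is the
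same as a morphism $R\to A_i$ whose restriction to $R_0$ factors through $S$.

Let $M_1$ be the affine modification of $X_1\times A_2$ along $\{h=0\}$ with center the graph of $\rho_1$.
Over an affine open set of $X_1$, lift $\rho_1$ to a morphism $\tilde\rho$ with values in $A_2$. Then $M_1$ is
the product of this open set with $\A^3$, with coordinates $(s-\tilde\rho)/h$, where $s=(s_0,s_1,s_2)$.
Another choice of $\tilde\rho$ changes these coordinates by a translation. So $M_1$ is a $G_a^3$-torsor over
$X_1$, and it is admissible. Moreover, for admissible $R$, a $\C[h]$-morphism $R\to M_1$ is the same as a
morphism $R\to A_1\times A_2$ whose restriction to $R_0$ factors through the diagonally embedded surface $S$.

Exchanging the indices, we get a $G_a^3$-torsor $M_2\to X_2$ with the same universal property. Hence
$M_1\cong M_2$. Since $X_2$ is affine, $M_2\cong X_2\times\A^3$.
\end{proof}

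\begin{lem}\label{lem:exponent}
For every $k\ge1$, we have $W_{k,1}(g)\times\A^4\cong W_{1,1}(g)\times\A^4$.
\end{lem}

\begin{proof}
Write $F=F_g$ and $W_k=W_{k,1}(g)$. On $W_{k+1}\times\A^3$, let $b=(b_0,b_1,b_2)$ be the coordinates of the
second factor and put $s'=s-u^kb$. By Taylor's formula,
\[
F(s)=F(s')+u^k\,\nabla F(s')\cdot b+u^{2k}R,
\]
where $R$ is a polynomial in $s',b,u$. With $v'=v-u^{k-1}R$, the functions $s',b,u,v'$ are coordinates of the
ambient affine space, and the equation $u^{k+1}v=F(s)$ becomes
\[
u^k\big(uv'-\nabla F(s')\cdot b\big)=F(s').
\]
Denote the coordinates on $W_k$ by $(s',u,v'')$. Then $W_{k+1}\times\A^3$ is the subvariety of
$W_k\times\A^4$ given by the equation
\[
uv'-\nabla F(s')\cdot b=v''
\]
in the coordinates $(v',b)$ of $\A^4$. The row $(u,-\nabla F(s'))$ has no zero on $W_k$, because $S$ is smooth.
Choose $e\in\SO(W_k)^4$ whose product with this row is $1$. Translation by the multiples of $e$ identifies the
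product of the subvariety and $\A^1$ with $W_k\times\A^4$. Thus $W_{k+1}\times\A^4\cong W_k\times\A^4$, and we
conclude by induction.
\end{proof}

\section{Degeneration of a line to a cuspidal curve}

From now on we fix an integer $a\ge2$ and put $P=x^{a+1}-y^a$. The curve $P=0$ is parametrized by
$(\tau^a,\tau^{a+1})$. The condition $(*)$ holds for each of the following two sets of data:
\begin{align*}
g&=P,& m_0&=x^{a-1}y(y-x),& c&=(1,1);\\
g&=x,& m_1&=y^{2a+1}(y-1),& c&=(0,1).
\end{align*}
For the first one, note that $m_0$ restricts to $\tau^{a^2+a+1}(\tau-1)$ on the curve. We write $F=F_P$ and
$W_{k,l}=W_{k,l}(P)$. Since $F_x=s_1-1$, we have $W_{1,1}(x)\cong\A^4$.

\begin{thm}\label{thm:first}
We have $\A^{10}\dg W_{1,1}\times\A^6$.
\end{thm}

The curve $\tau\mapsto(\tau^a,\tau^{a+1},t\tau)$ is a coordinate line of $\A^3$ for $t\ne0$ and a cuspidal
curve for $t=0$ (compare \cite[III, Example 9.8.4]{H}). Once the origin is removed, these curves are orbits of
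one $G_m$-action, and they move equisingularly in a suitable completion of $B$. We use this to put $U(x,m_1)$
and $U(P,m_0)$ in one log smooth family. This requires three lemmas.

On the open set $\Omega=\{xy\ne0\}$ of $B$ we take the coordinates $\tau=y/x$, $\lambda=x^{a+1}/y^a$ and
$\nu=hx/y$. Thus
\[
x=\lambda\tau^a,\qquad y=\lambda\tau^{a+1},\qquad h=\nu\tau,
\]
and $\Omega=G_m\times G_m\times\A^1$. Let $\ol\Omega=\BP^1\times G_m\times\A^1$ be obtained by allowing
$\tau=0,\infty$. Put
\[
\ol\Sigma=\{\lambda=1,\ \nu=t\}\subset\ol\Omega\times T,\qquad \Sigma=\ol\Sigma\cap(\Omega\times T).
\]
Then $\ol\Sigma\cong\BP^1\times T$, and the fiber $\Sigma_t$ is the above curve with the origin removed.

\begin{lem}\label{lem:base}
There is a normal completion $\ol B$ of $B$ which contains $\ol\Omega$ as an open set, with
$\ol\Omega\cap B=\Omega$, and on which
\[
\psi=(x^{a+1}:y^a:h^{a(a+1)}):B\to\BP^2
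\]
extends to a morphism.
\end{lem}

\begin{proof}
Let $B'$ be the normalization of the closure of the graph of $\psi$ in $\BP^3\times\BP^2$. It contains $B$ as
an open set. Let $O\subset\BP^2$ be the open set where the first two coordinates do not vanish, so that
$\psi^{-1}(O)=\Omega$. The formula
\[
(\tau,\lambda,\nu)\longmapsto
\big((\lambda\tau^a:\lambda\tau^{a+1}:\nu\tau:1),\ (\lambda:1:\nu^{a(a+1)}\lambda^{-a})\big)
\]
defines a finite morphism $\ol\Omega\to\BP^3\times O$ which restricts on $\Omega$ to the graph embedding.
Hence the part of $B'$ over $O$ is $\ol\Omega$. Apply Lemma \ref{lem:res} with $D=B'\setminus B$ and
$X^\circ=B\cup\ol\Omega$.
\end{proof}

Since $\ol\Sigma$ is proper over $T$, it is closed in $\ol B\times T$. In what follows, we let $G_a$ act on a
hypersurface $f_1\xi+f_2\eta=f_3$ by adding multiples of $(f_2,-f_1)$ to $(\xi,\eta)$. Outside the locus
$f_1=f_2=0$ of the base, this makes the hypersurface a $G_a$-torsor.

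\begin{lem}\label{lem:family}
There is an affine morphism $U\to B\times T$ with the following properties.
\begin{enumerate}
\item[(1)]
Over $\Omega\times T$, the variety $U$ is the hypersurface
\begin{equation}\label{eq:local}
(\lambda-1)\xi+(\nu-t)\eta=\tau-1.
\end{equation}
\item[(2)]
Over $(B\times T)\setminus\Sigma$, it is a $G_a$-torsor which extends the torsor given by
{\rm(\ref{eq:local})}.
\item[(3)]
The morphism $U\to T$ is a log smooth family, and $U\to B$ extends to a morphism $\ol U\to\ol B$ from a
relative normal completion.
\end{enumerate}
\end{lem}

\begin{proof}
Let $E$ be the reduced divisor $(\ol B\setminus B)\times T$ and put $L_n=\SO(nE)$ for $n\ge1$. On
$\ol\Omega\times T$, the sheaf $L_n$ is the pull-back of $\SO_{\BP^1}(n[0]+n[\infty])$, and $\tau-1$ is a
section of it. If $\xi$ and $\eta$ take values in $L_n$, the equation (\ref{eq:local}) defines an $L_n$-torsor
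over $(\ol\Omega\times T)\setminus\ol\Sigma$. Its class $\gamma_n$ is represented, with respect to the covering
by $\{\lambda\ne1\}$ and $\{\nu\ne t\}$, by the cocycle
\begin{equation}\label{eq:cocycle}
\frac{\tau-1}{(\lambda-1)(\nu-t)}.
\end{equation}

We first show that, for large $n$, this torsor extends to $(\ol B\times T)\setminus\ol\Sigma$. We have
$H^1(\ol\Omega\times T,L_n)=0$. So the Mayer--Vietoris sequence for the covering of $\ol B\times T$ by
$\ol\Omega\times T$ and the complement of $\ol\Sigma$ gives an exact sequence
\[
H^1((\ol B\times T)\setminus\ol\Sigma,L_n)\to H^1((\ol\Omega\times T)\setminus\ol\Sigma,L_n)
\xrightarrow{\ \delta\ } H^2(\ol B\times T,L_n).
\]
The classes $\delta(\gamma_n)$ are compatible as $n$ grows. They define an element of
\[
\varinjlim H^2(\ol B\times T,L_n)=H^2(B\times T,\SO),
\]
namely the image of the class of (\ref{eq:cocycle}) under the connecting map for the covering of $B\times T$ by
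$\Omega\times T$ and the complement of $\Sigma$. Let $G_m$ act on $B\times T$ so that $x,y,h,t$ have weights
$a,a+1,1,0$. Then $\tau$ has weight $1$, while $\lambda$ and $\nu$ have weight $0$. The covering is stable
under this action, so the connecting map preserves weights. The cocycle (\ref{eq:cocycle}) is a sum of terms of
weights $1$ and $0$. On the other hand, $H^2(B\times T,\SO)$ has the basis $x^{-i}y^{-j}h^{-l}t^e$ with
$i,j,l\ge1$ and $e\ge0$, all of whose elements have negative weight. Hence our element is zero, and
$\delta(\gamma_n)=0$ for some $n$. Fix such an $n$ and an extension of the torsor.

Complete the extended torsor to a $\BP^1$-bundle by adding a section at infinity. Over $\ol\Omega\times T$,
consider the hypersurface
\[
\mathcal H:\quad(\lambda-1)\xi+(\nu-t)\eta=(\tau-1)\zeta
\]
in the bundle of lines in $L_n\oplus L_n\oplus\SO$. The two agree over $(\ol\Omega\times T)\setminus\ol\Sigma$,
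so they glue to a variety $U'$ which is proper over $\ol B\times T$. The section at infinity and $\{\zeta=0\}$
glue to a relatively ample Cartier divisor $D_\infty$. Hence $U'$ is projective over $T$. Let $D'$ be the union
of $D_\infty$ and the inverse image of $E$, and put $U=U'\setminus D'$. Then $U\to B\times T$ is affine and
satisfies (1) and (2).

Outside the inverse image of $\ol\Sigma$, the variety $U'$ is smooth over $T$ and $D'$ is relatively SNC.
Over $\ol\Omega\times T$, the substitution $\nu'=\nu-t$ identifies the pair $(\mathcal H,D'\cap\mathcal H)$
with a product $(\mathcal H_0,D'_0)\times T$. Where $\tau\ne0,\infty$, both $\mathcal H_0$ and its divisor
$\zeta=0$ are smooth, because the partial derivatives of the equation with respect to $\lambda,\nu',\tau$ are
$\xi,\eta,-\zeta$. So $(\mathcal H_0,D_0')$ is a smooth variety with an SNC divisor, except possibly in the
fibers over the two points $\tau=0,\infty$ of $\ol\Sigma_0$. These fibers are complete and contained in $D_0'$.
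Resolve $(\mathcal H_0,D_0')$ by Lemma \ref{lem:res}, with centers over these two fibers. The products of the
centers with $T$ are proper over $T$, so we can perform the corresponding blowing-ups on $U'$. The result is a
relative normal completion of $U$ which maps to $\ol B$.
\end{proof}

\begin{lem}\label{lem:fibers}
We have $U_0\cong U(P,m_0)$, and $U_t\cong U(x,m_1)$ for every $t\ne0$.
\end{lem}

\begin{proof}
Fix $t\in\C$. Suppose that $f_1,f_2\in\C[x,y,h]$ generate the ideal sheaf of $\Sigma_t$ on $B$. On the affine
open set $\Omega$, write
\[
\begin{pmatrix}f_1\\ f_2\end{pmatrix}=M\begin{pmatrix}\lambda-1\\ \nu-t\end{pmatrix}
\]
with a matrix $M$ of regular functions. Both pairs give bases of the conormal bundle of $\Sigma_t$, so $\det M$
has no zero on $\Sigma_t$. Suppose further that $f_3\in\C[x,y,h]$ agrees with $(\tau-1)\det M$ on $\Sigma_t$.
We claim that $U_t$ is isomorphic to
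\[
X=\{f_1\xi+f_2\eta=f_3\}\subset B\times\A^2.
\]

Write $f_3=(\tau-1)\det M+b_1f_1+b_2f_2$ on $\Omega$, and let $\adj M$ be the adjugate matrix. The formula
\[
(\xi,\eta)\longmapsto(\xi,\eta)\adj M+(b_1,b_2)
\]
defines a morphism $\varphi:U_t|_\Omega\to X|_\Omega$. It is an isomorphism where $\det M\ne0$. Since
$(\nu-t,\,1-\lambda)\adj M=(f_2,-f_1)$, it is $G_a$-equivariant, and hence an isomorphism of torsors over
$\Omega\setminus\Sigma_t$. Thus $\varphi$ is an isomorphism.

The sheaf of torsor isomorphisms from $U_t$ to $X$ is a $G_a$-torsor over $B\setminus\Sigma_t$, and $\varphi$
trivializes it over $\Omega\setminus\Sigma_t$. Gluing it to the trivial torsor over $\Omega$, we get a
$G_a$-torsor over $B$. This has a section because $H^1(B,\SO)=0$. The section gives an isomorphism from $U_t$
to $X$ over $B\setminus\Sigma_t$ which, over $\Omega\setminus\Sigma_t$, is $\varphi$ followed by the
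translation by a function regular on $\Omega$. It therefore extends to an isomorphism over $B$. This proves the
claim.

For $t=0$, take $f_1=P=y^a(\lambda-1)$ and $f_2=h=\tau\nu$. On $\Sigma_0$ we have $\det M=\tau^{a^2+a+1}$, so
we can take $f_3=m_0$. Then $X=U(P,m_0)$.

For $t\ne0$, put $\theta=h/t$ and take
\[
f_1=x-\theta^a=\tau^a\big(\lambda-(\nu/t)^a\big),\quad
f_2=y-\theta^{a+1}=\tau^{a+1}\big(\lambda-(\nu/t)^{a+1}\big).
\]
On $\Sigma_t$ we have $\theta=\tau$ and $\det M=-\tau^{2a+1}/t$, so we can take
$f_3=-\theta^{2a+1}(\theta-1)/t$. The functions $(f_1,\theta,f_2)$ are coordinates on $\A^3$ which vanish at
the origin. Renaming them $(x,y,h)$ and rescaling $\xi$ and $\eta$, we obtain $X\cong U(x,m_1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:first}]
We make the family affine by Jouanolou's device \cite{J}. The affine variety
\[
Q=\{\alpha_0x^{a+1}+\alpha_1y^a+\alpha_2h^{a(a+1)}=1\}\subset\A^6
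\]
is a torsor over $B$ under the restriction of the vector bundle
\[
K=\operatorname{Ker}\big(\SO_{\ol B}^{\oplus3}\to\psi^*\SO_{\BP^2}(1)\big).
\]
Put $Y=U\times_BQ$. It is affine over $Q\times T$, hence affine. By Lemmas \ref{lem:torsor} and
\ref{lem:family}, it is a log smooth family over $T$.

Fix $t$, and let $g=P$ if $t=0$ and $g=x$ otherwise. By Lemmas \ref{lem:fibers} and \ref{lem:asanuma}, there is
a $G_a^3$-torsor $M\to U_t$ with $M\cong W_{1,1}(g)\times\A^3$. The fiber product $Y_t\times_{U_t}M$ is a
$G_a^3$-torsor over $Y_t$ and a torsor over $M$ under the pull-back $K_M$ of $K$. Both torsors are trivial,
since $Y_t$ and $M$ are affine. So $Y_t\times\A^3$ is the total space of $K_M$. The exact sequence
$0\to K_M\to\SO_M^{\oplus3}\to\SO_M\to0$ splits, and therefore
\[
Y_t\times\A^4\cong M\times\A^3\cong W_{1,1}(g)\times\A^6.
\]
This is $\A^{10}$ for $t\ne0$ and $W_{1,1}\times\A^6$ for $t=0$. Thus $Y\times\A^4\to T$ is the required
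family.
\end{proof}

\section{Degenerations of the affine space}

A variety is {\em $\A^1$-connected} if two general points of it lie in the image of a morphism from $\A^1$
(see \cite{CZ}). The {\em Makar-Limanov invariant} $\ML(X)$ of an affine variety $X$ is the ring of regular
functions which are invariant under all $G_a$-actions on $X$. The affine space is $\A^1$-connected and has
$\ML(\A^n)=\C$.

We need the following case of a theorem of Brownawell--Masser \cite{BrM} and Voloch \cite{V}.

\begin{lem}\label{lem:abc}
Let $f_1,\dots,f_4$ be complex polynomials in one variable, not all constant and without a common zero.
Suppose that $f_1+f_2+f_3+f_4=0$ and that no nonempty proper subsum vanishes. If $f_1f_2f_3f_4$ has $N$
distinct zeros, then $\max_i\deg f_i\le3(N-1)$.
\end{lem}

The variety $W_{k,k+1}$ is the affine modification of $W_{k,1}$ along $\{v=0\}$ with center $\{u=v=0\}$, since
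the substitution $u=vw$ turns $u^kv$ into $w^kv^{k+1}$. In particular, it is smooth and irreducible.

\begin{lem}\label{lem:curves}
Suppose that $a\ge12$ and $k\ge12$. Then there is a proper closed subset of $W_{k,k+1}$ which contains the
image of every non-constant morphism $\A^1\to W_{k,k+1}$.
\end{lem}

\begin{proof}
Put $x=1+s_0s_1$ and $y=1+s_0s_2$. On $W_{k,k+1}$ we have
\begin{equation}\label{eq:four}
x^{a+1}-y^a-s_0-s_0u^kv^{k+1}=0.
\end{equation}
Let $Z$ be the zero set of the function
\[
s_0\,s_1\,x\,y\,u\,v\,(x^{a+1}-y^a)(x^{a+1}-s_0)(y^a+s_0).
\]
None of the factors vanishes identically, so $Z$ is a proper closed subset. Consider a morphism
$\A^1\to W_{k,k+1}$ whose image is not contained in $Z$, and regard all the functions above as polynomials on
$\A^1$. By the choice of $Z$, no nonempty proper subsum of (\ref{eq:four}) vanishes. The four terms have no
common zero, because $x=1$ wherever $s_0=0$.

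Let $d$ be the largest degree of the four terms and suppose that $d>0$. Since $x-1=s_0s_1\neq0$, we have
\[
\deg s_0\le\deg x\le\frac{d}{13},\qquad \deg y\le\frac d{12},\qquad \deg u+\deg v\le\frac d{12}.
\]
Every zero of the product of the four terms is a zero of $s_0xyuv$. So Lemma \ref{lem:abc} gives
\[
d<3\Big(\frac{2}{13}+\frac{2}{12}\Big)d=\frac{25}{26}\,d,
\]
which is absurd. Hence the four terms are nonzero constants. Then $x,y,s_0,u,v$ are constant, and so are $s_1$
and $s_2$.
\end{proof}

We can now prove our main results. The case $a=k=12$ is the one described in the introduction.

\begin{thm}\label{thm:chain}
Let $a,k\ge12$ and $n\ge10$. Then the following assertions hold.
\begin{enumerate}
\item[(1)]
$\A^n\dg W_{1,1}\times\A^{n-4}$ and $W_{1,1}\times\A^{n-4}\dg W_{k,k+1}\times\A^{n-4}$.
\item[(2)]
The variety $X=W_{k,k+1}\times\A^{n-4}$ is not $\A^1$-connected, and $\ML(X)=\SO(W_{k,k+1})$. In particular,
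$X$ is not isomorphic to $\A^n$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) The first degeneration is the one of Theorem \ref{thm:first}, multiplied by $\A^{n-10}$. For the second,
apply Theorem \ref{thm:rotation} to $W=W_{k,1}$ and $p=v$. The zero scheme of $v$ is $\{F=0\}\times\Spec\C[u]$,
and $\{F=0\}$ is smooth by Lemma \ref{lem:surface}. As noted above, $W'\cong W_{k,k+1}$. Hence
\[
W_{k,1}\times\A^{n-4}\dg W_{k,k+1}\times\A^{n-4}.
\]
The left-hand side is isomorphic to $W_{1,1}\times\A^{n-4}$ by Lemma \ref{lem:exponent}.

(2) By Lemma \ref{lem:curves}, every morphism $\A^1\to X$ through a general point of $X$ has its image in a
fiber of the projection to $W_{k,k+1}$. So $X$ is not $\A^1$-connected. Applied to the orbits of a
$G_a$-action, the same fact gives $\SO(W_{k,k+1})\subset\ML(X)$. The translations of $\A^{n-4}$ give the
opposite inclusion.
\end{proof}

\begin{thm}\label{thm:main}
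For every $n\ge10$, there is a log smooth family $Y\to\A^1$ with $Y$ affine such that $Y_t\cong\A^n$ for every
$t\ne0$, while $Y_0$ is not isomorphic to $\A^n$. The fiber $Y_0$ is an exotic affine space.
\end{thm}

\begin{proof}
Take $a=k=12$. If $W_{1,1}\times\A^{n-4}$ is not isomorphic to $\A^n$, the first family of Theorem
\ref{thm:chain}~(1) has the required property. If it is isomorphic to $\A^n$, the second family has it, by
Theorem \ref{thm:chain}~(2). In both cases $Y_0$ is diffeomorphic to $Y_1\cong\A^n$.
\end{proof}

\begin{remark}
The assertion that $\A^n$ is connected by log smooth families to a variety which is not $\A^1$-connected does
not depend on the alternative in the last proof. Thus no invariant of logarithmic deformations can distinguish
$\A^n$ from the hypersurface $W_{12,13}\times\A^{n-4}$ of $\A^{n+1}$ when $n\ge 10$.
\end{remark}

The bound $n\ge10$ comes from the stabilizations in Sections 3 and 4, and we have no reason to think that it is
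optimal. Example \ref{ex:threefold} shows that $\A^1$-connectedness can be lost already in a family of affine
threefolds. The following question is not answered by our method.

\begin{prob}
What is the least $n$ for which $\A^n\dg X$ with $X\not\cong\A^n$? In particular, does $\A^3\dg X$ imply
$X\cong\A^3$?
\end{prob}

\end{document}
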